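\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Tensor tomography on nonconvex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic ray transform is injective on solenoidal tensor fields of every order on any compact nontrapping surface in which no geodesic has three mutually conjugate points. The boundary and the topology are arbitrary. Some restriction is necessary: we construct nontrapping discs, with at most four mutually conjugate points on each geodesic, for which the kernel is infinite dimensional.
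\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian surface with smooth boundary. Neither orientability of $M$ nor convexity of $\partial M$ is assumed. We suppose that $M$ is \emph{nontrapping}: it contains no geodesic of infinite length. By compactness, the lengths of its geodesic segments are then bounded. A \emph{chord} is a geodesic segment with endpoints on $\partial M$ and all other points in the interior. We view a symmetric $m$-tensor field $f$ as the function $f(x,v)=f_x(v,\dots,v)$ on the unit circle bundle $SM$. Its ray transform is the function on chords
\[
If(\gamma)=\int f(\gamma(t),\dot\gamma(t))\,dt .
\]
Let $d$ be the symmetrized covariant derivative. The \emph{potential} tensors, those of the form $dh$ with $h|_{\partial M}=0$, lie in the kernel of $I$. One calls $I$ \emph{$s$-injective} if the kernel contains nothing else. For $m=0$ this means injectivity.

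Paternain, Salo and Uhlmann \cite{PSU} proved $s$-injectivity for all $m$ when $M$ is simple, that is, when $\partial M$ is strictly convex and there are no conjugate points. Our main result removes the first condition and at the same time relaxes the second.

\begin{Theorem}\label{main}
Let $(M,g)$ be a compact nontrapping surface with smooth boundary, in which no geodesic segment contains three mutually conjugate points. Let $m\ge0$, and let $f$ be a smooth symmetric $m$-tensor field with $If=0$. Then $f=dh$ for a smooth symmetric $(m-1)$-tensor field $h$ with $h|_{\partial M}=0$. For $m=0$ the conclusion is $f=0$.
\end{Theorem}

The hypothesis says that for each $(x,v)\in SM$, one of the two geodesics with initial vectors $\pm v$ leaves $M$ before its first conjugate point. It holds if the curvature satisfies $K\le1$ and all geodesic segments are shorter than $2\pi$. In particular it holds for every domain in the round sphere that contains no great circle. For an example, remove three caps of radius $\pi/4$ with centres equally spaced on the equator. Every great circle meets a cap, the boundary is strictly concave everywhere, and the two poles are conjugate in $M$.

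One would like to assume nothing but nontrapping. This is impossible, and ``first conjugate point'' above cannot even be replaced by ``second conjugate point''.

\begin{Theorem}\label{counter}
There are real-analytic nontrapping discs with strictly concave boundary, arbitrarily close to the round hemisphere, with the following properties. No geodesic segment contains five mutually conjugate points. For every $m\geq 0$, the kernel of $I$ on smooth symmetric $m$-tensor fields is infinite dimensional modulo potential tensors.
\end{Theorem}

Earlier extensions of \cite{PSU} go in two directions. In the first, conjugate points are excluded. Guillarmou, Mazzucchelli and Tzou \cite{GMT} proved $s$-injectivity on nontrapping surfaces with arbitrary boundary and no conjugate points; see also \cite{D}. Lefeuvre \cite{Le} allowed a hyperbolic trapped set when the boundary is strictly convex.

In the second direction the boundary stays strictly convex. It was conjectured in \cite{PSU} that nontrapping then suffices, although conjugate points cause singularities to cancel and destroy stability \cite{MSU}. The real-analytic case was treated in \cite{MST}, and the conjecture has recently been proved in \cite{LG} and \cite{TT}. Both papers also prove local injectivity near a strictly convex boundary point, and \cite{LG} has partial data results that allow trapping. The example with three caps has conjugate points and no convex boundary point, so it lies outside both directions.

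Theorem \ref{main} comes from a unique continuation result for the transport equation, Proposition \ref{ucp}. It crosses a curve of any curvature, and it needs information along only one of the two tangent rays. This resembles the microlocal form of Holmgren's theorem, in which the absence of one of the two conormal directions from the analytic wave front set is enough. Our metric is only smooth, and analyticity comes instead from the complex structure of the transport twistor space \cite{LM,BP}. Two fibrewise holomorphic first integrals embed the geodesics near a point as a totally real surface in $\C^2$, and points of $M$ become analytic discs attached to it. Such maps were studied in \cite{BMP}, and holomorphic first integrals are also the tool of \cite{LG}. We push the discs into wedges and continue their moments analytically, in the spirit of the propagation theorems for CR functions \cite{Tu}.

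Section \ref{sec:prelim} collects background, and Section \ref{sec:integrals} constructs the first integrals. Section \ref{sec:proof} proves Theorem \ref{main}, and Section \ref{sec:counter} proves Theorem \ref{counter}. The proof of Theorem \ref{main} gives a more general statement, which allows any number of conjugate points. Let $\Sigma$ be the set of $(x,v)\in SM$ such that both geodesics with initial vectors $\pm v$ reach a point conjugate to $x$ without leaving $M$.

\begin{Theorem}\label{general}
Let $(M,g)$ be a compact nontrapping surface with smooth boundary. Suppose that there is $\rho\in C^\infty(M)$, all of whose critical points have positive definite Hessian, such that
\[
\Hess\rho(v,v)>0\quad\text{whenever }(x,v)\in\Sigma\text{ and }d\rho(v)=0 .
\]
Then $I$ is $s$-injective on smooth symmetric tensor fields of every order.
\end{Theorem}

Theorem \ref{main} is the case $\Sigma=\emptyset$, with $\rho$ any function without critical points. A nontrapping surface with strictly convex boundary has a strictly convex function (see \cite{BGL} and \cite[Lemma 2.2]{PSUZ}). Thus Theorem \ref{general} contains both the theorem of \cite{GMT} quoted above and the conjecture of \cite{PSU}. Our proof uses neither.

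Theorems \ref{main} and \ref{counter} leave one case undecided, and we have not been able to settle it.

\begin{Question}
Is $I$ $s$-injective on every compact nontrapping surface in which no geodesic segment contains four mutually conjugate points?
\end{Question}

\section{Preliminaries}\label{sec:prelim}

We regard $M$ as a domain in a closed surface $(N,g)$, with geodesic vector field $X$ and flow $\varphi_t$. Over an open set with an oriented orthonormal frame, let $\vartheta$ be the angle in the fibres of $SN$. A distribution $u$ has a Fourier expansion $u=\sum u_k$, where the \emph{mode} $u_k$ has the form $\tilde u_k(x)e^{ik\vartheta}$. Partial sums are written $u_{<k}$ and $u_{\ge k}$. We call $u$ \emph{holomorphic} if $u_{<0}=0$, and \emph{even} if its odd modes vanish. It has \emph{degree} $\le k$ if $u_j=0$ for $|j|>k$. This last notion does not depend on the orientation, and degree $\le-1$ means $u=0$.

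One has $X=\eta_++\eta_-$, where $\eta_\pm$ shift modes by $\pm1$ and act on each mode as Cauchy--Riemann operators. Symmetric $m$-tensors correspond to functions of degree $\le m$ and parity $(-1)^m$ in $v$, and $d$ corresponds to $X$. We need the holomorphic integrating factors of \cite[Sections 2 and 5]{PSU}.

\begin{Proposition}\label{factor}
On a simple surface, for each integer $k$ there is a smooth even holomorphic function $\phi$ with $X(e^{ik\vartheta+\phi})=0$.
\end{Proposition}

Next let $L\subset\C^2$ be a smooth totally real surface, with normal bundle $\mathcal N=\C^2/TL$. Fix a metric on $\mathcal N$ and a tubular neighbourhood, so that points near $L$ are written $(q,\xi)$ with $q\in L$ and $\xi\in\mathcal N_q$. A \emph{wedge} is a set
\[
\{(q,\xi):q\in O,\ \xi\in C,\ 0<|\xi|<\delta\},
\]
where the edge $O$ is a disc in $L$ and $C$ is an open convex cone in an orthonormal trivialization of $\mathcal N$ over $O$. A holomorphic function $W$ in a wedge is \emph{tempered} if $W=O(|\xi|^{-k})$ for some $k$. We use the following form of a standard fact.

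\begin{Lemma}\label{approach}
A tempered $W$ has a boundary value $bW\in\mathcal D'(O)$ with the following property. Let $A_\eps:\mathcal M\to\C^2$, $\eps\geq0$, be a smooth family of maps. Suppose that $A_0$ is a submersion into $O$ and that the class of $\partial_\eps A_\eps|_{\eps=0}$ in $\mathcal N$ lies in $C$ at every point. Then $W\circ A_\eps\to A_0^*(bW)$ in $\mathcal D'(\mathcal M)$ as $\eps\to0^+$.
\end{Lemma}

\begin{proof}
Work near $q\in O$, and take $\nu\in\C^2$ whose class lies in $C$. Integrate $W$ repeatedly along complex lines parallel to $\nu$, starting from a transversal complex line through $q+\delta'\nu$, with $\delta'$ small. Each integration lowers the order of growth by one. So near $q$ we have $W=\partial_\nu^r\widetilde W$, with $\widetilde W$ holomorphic and continuous up to the edge.

Since $TL$ spans $\C^2$ over $\C$, there are complex vector fields $T_\eps$ on $\mathcal M$, smooth in $\eps$, with $T_\eps A_\eps=\nu$. There is also a unique complex vector field $T$ on $L$ that sends the inclusion $L\to\C^2$ to $\nu$. Then
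\[
W\circ A_\eps=T_\eps^r(\widetilde W\circ A_\eps)\to T_0^r(\widetilde W\circ A_0)=A_0^*\big(T^r\widetilde W|_L\big).
\]
Set $bW=T^r\widetilde W|_L$.
\end{proof}

We say that $w\in\mathcal D'(L)$ \emph{extends at} $(q,n)\in\mathcal N$ if $w=bW$ on the edge of some wedge with $q\in O$ and $n\in C$.

\begin{Proposition}\label{eow}
\emph{(a)} If $bW=0$, then $W=0$.

\emph{(b)} If $w$ extends at $(q,n_1)$ and at $(q,n_2)$, with $n_1,n_2$ linearly independent, then $w$ extends at $(q,n_1+n_2)$.
\end{Proposition}

Part (a) is \cite[Proposition 2.4]{EG}. Part (b) is the edge of the wedge theorem for smooth edges. It follows from the description of wedge extension by the hypo-analytic wave front set, due to Baouendi, Chang and Treves \cite{BCT} and stated in \cite[Proposition 2.5]{EG}. Indeed, the intersection of the polars of two cones is the polar of their sum.

A point common to two wedges lies in a third wedge contained in both. By (a), all the extensions of $w$ therefore fit together to a single holomorphic function on the union of their wedges.

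\section{Holomorphic first integrals}\label{sec:integrals}

Throughout this section $\gamma:[0,\ell]\to N$ is a geodesic with no point conjugate to $\gamma(0)$. We first show that, after stretching in the normal direction, the geodesics near $\gamma$ are almost straight lines. Let $D$ be the open unit disc in the plane of $z=x+iy$, and let $Y_0=\cos\theta\,\partial_x+\sin\theta\,\partial_y$.

\begin{Lemma}\label{flatten}
There is a disc $\Omega\supset\overline D$ such that, for small $\eps>0$, there are an immersion $\Phi:\Omega\to N$ and a real vector field
\[
Y=\cos\theta\,E_1+\sin\theta\,E_2+\lambda\,\partial_\theta,\qquad \lambda=\lambda_1(z)\cos\theta+\lambda_2(z)\sin\theta,
\]
on $\C\times S^1$, with $E_1,E_2$ a frame on $\C$, having the following properties.
\begin{enumerate}
\item[(a)] $\Phi$ maps a segment of $D\cap\R$ onto $\gamma$.
\item[(b)] Over $\Omega$, the orbits of $Y$ are the geodesics of $\Phi^*g$ up to parametrization.
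\item[(c)] $Y=Y_0$ outside a fixed compact set, and $Y\to Y_0$ in $C^\infty$ as $\eps\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Jacobi equation $j''+Kj=0$ has a positive solution $j$ on a neighbourhood of $[0,\ell]$. Let $(t,r)$ be Fermi coordinates along $\gamma$. Put $y=r/j(t)$, and let $x$ be an affine function of $\int j^{-2}dt$. We normalize $x$ so that $[0,\ell]$ corresponds to a subinterval of $(-1,1)$ and the coordinates are defined for $|x|\le R$, with $R>1$.

Nonvertical geodesics solve $y''=F(x,y,y')$, where $F=\sum_{k=0}^3F_k(x,y)p^k$. The axis is a solution, and the linearized equation has the solutions $1$ and $x$. Hence $F_0=O(y^2)$ and $F_1=O(y)$. We define $\Phi$ by replacing $y$ with $\eps y$. This replaces $F$ with $F^\eps=\eps^{-1}F(x,\eps y,\eps p)$, whose coefficients tend to $0$ in $C^\infty$ on $\{|z|\le R\}$.

We next solve
\begin{equation}\label{burgers}
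(\partial_x+P\partial_y)P=F^\eps(x,y,P)
\end{equation}
with $P$ close to $i$. This amounts to choosing a Weyl structure with the given geodesics, as in \cite{Me}. Let $T:C^{\alpha}\to C^{1,\alpha}$ be a bounded right inverse of $\partial_x+i\partial_y$ on $\{|z|\le R\}$. For $P=i+Tk$ the equation reads $k=F^\eps(x,y,i+Tk)-(Tk)\,\partial_yTk$. The contraction principle gives a solution with $k\to0$ as $\eps\to0$. By interior elliptic estimates, $P$ is smooth and tends to $i$ in $C^\infty$ on smaller discs.

Define $E_1+iE_2=\partial_x+P\partial_y$. The direction $\theta$ has slope $p=\Re P+\tau\Im P$, where $\tau=\tan\theta$. Along a geodesic,
\[
(\Im P)\frac{d\tau}{dx}=F^\eps(x,y,p)-(\partial_x+p\partial_y)\Re P-\tau(\partial_x+p\partial_y)\Im P .
\]
The right side is a real cubic in $\tau$, and by \eqref{burgers} it vanishes at $\tau=i$. Thus $d\tau/dx=(1+\tau^2)(\lambda_1+\lambda_2\tau)$, which gives (b). Finally, cut off $E_1-\partial_x$, $E_2-\partial_y$, $\lambda_1$ and $\lambda_2$ outside a disc $\Omega$ of radius between $1$ and $R$.
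\end{proof}

For small $\eps$ the discs $\overline D$ and $\overline\Omega$ are simple, since simplicity is stable under small changes of $Y_0$ and does not depend on parametrization. In the rest of this section, modes are taken with respect to $\theta$. The operator $Y$ shifts them by $\pm1$. Even functions are functions of $\mu=e^{2i\theta}$, and the even holomorphic ones extend to the disc $\DD=\{|\mu|<1\}$.

\begin{Lemma}\label{split}
Let $\eps$ be small, and let $u$ be an even distribution over $\Omega$ such that $Yu$ has only modes $\ge-1$. Then there is an even distribution $w$ over a neighbourhood of $\overline D$ such that $Yw=0$ and $u-w$ is holomorphic. If $u$ is smooth, so is $w$. If $u$ depends on $\eps$ and $u_{<0}\to0$ in $C^\infty$ as $\eps\to 0$, then $w\to0$ in $C^\infty$.
\end{Lemma}

\begin{proof}
We first find an even $q$ with $Yq=0$ and $q_{-2}=u_{-2}$, following the method of \cite{PU}. Let $c$ be a compactly supported distribution on $\C$. The integral of $ce^{-2i\theta}$ over the orbits of $Y$ is a first integral $q^c$. It is even because $\theta\mapsto\theta+\pi$ reverses $Y$. Its coefficient of $e^{-2i\theta}$ is
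\[
G_\eps c(z)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_\R c(z(t))\,e^{2i(\theta-\theta(t))}\,dt\,d\theta,
\]
where $(z(t),\theta(t))$ is the orbit through $(z,\theta)$. In polar coordinates, the kernel of $G_\eps$ is $|z-z'|^{-1}$ times a smooth function that tends to $1/\pi$ in $C^\infty_{\rm loc}$. So $G_\eps$ is a pseudodifferential operator of order $-1$, and it converges as such to $G_0=2(-\Delta)^{-1/2}$; compare \cite{FSU}.

Take a real $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline D$. On a large flat torus put
\[
B_\eps=\chi G_\eps\chi+(1-\chi)(1-\Delta)^{-1/2}(1-\chi).
\]
The operator $B_0$ is elliptic and positive, hence invertible from $H^s$ to $H^{s+1}$ for all $s$. For small $\eps$, the operator $B_\eps$ is elliptic and invertible for $s=0$, and therefore for all $s$. Also $B_\eps^{-1}\to B_0^{-1}$ in each of these operator norms. Let $q=q^c$ with $c=\chi B_\eps^{-1}(\chi\tilde u_{-2})$. Then $q_{-2}=u_{-2}$ near $\overline D$.

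Now $u-q$ is even and has no mode $-2$. Hence $Y\big((u-q)_{<0}\big)$ consists of the modes $\le-3$ of $Y(u-q)$, and these vanish. So
\[
w=q+(u-q)_{<0}=u_{<0}+q_{\ge0}
\]
has the required properties.
\end{proof}

The components of $\beta^0=(\mu,z-\mu\bar z)$ are even holomorphic first integrals of $Y_0$. Take the first integral of $Y$ that equals $\beta^0$ on the incoming part of each orbit, and let $u$ be its even part. Then $u\to\beta^0$ in $C^\infty_{\rm loc}$. Lemma \ref{split} gives an even holomorphic first integral $\beta=u-w$ of $Y$. It extends to a smooth map
\[
\beta:\overline D\times\overline\DD\to\C^2,
\]
holomorphic in $\mu$, which tends to $\beta^0$ in $C^\infty$ as $\eps\to0$.

Put $E=(E_1-iE_2)/2$ and $E_\perp=-\sin\theta\,E_1+\cos\theta\,E_2$. For small $\eps$, the vectors $\partial_\mu\beta$ and $E\beta$ are everywhere independent over $\C$, since this is true for $\beta^0$. On $|\mu|=1$ the equation $Y\beta=0$ gives
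\begin{equation}\label{tangent}
\partial_\theta\beta=2i\mu\,\partial_\mu\beta,\qquad E_\perp\beta=2ie^{i\theta}E\beta+i\lambda\,\partial_\theta\beta .
\end{equation}
Hence $\beta$ induces a totally real immersion of the manifold of unoriented chords of $D$, with tangent plane spanned by the vectors \eqref{tangent}.

Fix $z_0\in D$. The immersion is injective on the circle of chords through $z_0$, because the first component of $\beta$ is $C^1$ close to $\mu$. It therefore embeds a neighbourhood of this circle as a totally real surface $L\subset\C^2$. We identify these chords with their images in $L$. An even first integral over $D$ then defines a distribution on $L$.

If $(z,\mu)$ lies on the chord $q\in L$, let $n(z,\mu)\in\mathcal N_q$ be the class of $-\mu\partial_\mu\beta(z,\mu)$. For $\beta^0$, write $z=e^{i\theta}(t+is)$. The surface is then locally defined by the functions $-\log|\zeta_1|$ and $\Re(\zeta_1^{-1/2}\zeta_2)$. In the corresponding coordinates on the normal plane, $n=(1,t)$. So for small $\eps$, along every chord in $L$,
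\begin{equation}\label{rotate}
\begin{gathered}
n\text{ stays in an open half plane of }\mathcal N_q,\\
n\text{ and }\partial_tn\text{ are linearly independent.}
\end{gathered}
\end{equation}
From now on $\eps$ is fixed.

\begin{Lemma}\label{wedge}
Let $w$ be an even distribution over $D$ with $Yw=0$. Suppose that $w$ is holomorphic over an open set $U\subset D$, and let $W_U$ be its extension to $U\times\DD$.
\begin{enumerate}
\item[(a)] On $U\times\DD$ the map $\beta$ is a local diffeomorphism, and $W_U$ is locally a holomorphic function of $\beta$.
\item[(b)] Let $(z,\mu)\in U\times\partial\DD$ lie on a chord $q\in L$. Then $w$ extends at $(q,n(z,\mu))$, by a function $W$ with $W\circ\beta=W_U$ near $(z,\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On even holomorphic functions, $e^{i\theta}Y$ acts as the vector field
\[
\Xi=\bar E+\mu E+\big((i\lambda_1-\lambda_2)+(i\lambda_1+\lambda_2)\mu\big)\mu\,\partial_\mu .
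\]
Hence $\Xi$ and $\partial_{\bar\mu}$ annihilate both $\beta$ and $W_U$. For $|\mu|<1$, these two fields and their conjugates span the complexified tangent space. Since $\partial_\mu\beta$ and $E\beta$ are independent, $\beta$ is a local diffeomorphism that takes the span of $\Xi,\partial_{\bar\mu}$ to the antiholomorphic tangent space. This proves (a).

For (b), use as coordinates the chord $q$, the time $t$ along it, and $r=1-|\mu|$. In the tubular neighbourhood,
\[
\beta(q,t,r)=\big(q+O(r),\ r\,n(q,t)+O(r^2)\big).
\]
Introduce polar coordinates in the fibres of $\mathcal N$. By \eqref{rotate}, $\beta$ becomes a local diffeomorphism of manifolds with boundary. So it maps a one-sided neighbourhood of $(z,\mu)$ diffeomorphically onto a wedge. Put $W=W_U\circ\beta^{-1}$ there.

For some $s$, the distribution $W_U(\cdot,\mu)$ is $O(r^{-s})$ in $H^{-s}_{\rm loc}$. Apply the mean value property, with a smooth radial weight, on balls in $\C^2$ of radius comparable to $r$. This shows that $W$ is tempered in a slightly smaller wedge. Lemma \ref{approach}, applied to the maps $\beta(z,(1-r)\mu)$, gives $bW=w$.
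\end{proof}

\begin{Lemma}\label{RH}
For every smooth $\nu:\partial\DD\to\C^2$ there is a smooth $h:\overline\DD\to\C^2$, holomorphic in $\DD$, with $h(\mu)-\nu(\mu)\in T_{\beta(z_0,\mu)}L$ for $|\mu|=1$.
\end{Lemma}

\begin{proof}
Write $\nu=\nu_1\partial_\mu\beta+\nu_2E\beta$, with $\beta$ differentiated at $(z_0,\mu)$. The function $\Re(e^{-i\theta}\nu_2)$ has only odd modes. It is therefore the real part of a function with only positive odd modes. Thus there is a holomorphic $h_2(\mu)$ with $h_2-\nu_2\in ie^{i\theta}\R$. By \eqref{tangent}, $\nu-h_2E\beta$ is congruent modulo $TL$ to $\nu_1'\partial_\mu\beta$ for some smooth $\nu_1'(\mu)$. Choose a holomorphic $h_1$ with $\Re(\bar\mu(h_1-\nu_1'))=0$ on the circle, and set $h=h_1\partial_\mu\beta+h_2E\beta$.
\end{proof}

\section{Proof of injectivity}\label{sec:proof}

Theorem \ref{general}, and with it Theorem \ref{main}, follows from the next result.

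\begin{Proposition}\label{ucp}
Let $f$ be a symmetric $m$-tensor field on $N$ with distributional coefficients. Let $u\in\mathcal D'(SN)$ have parity $(-1)^{m-1}$ and satisfy $Xu=-f$. Let $U$ be the largest open subset of $N$ over which $u$ has degree $\le m-1$. Assume the following at a point $x_0$.
\begin{enumerate}
\item[(i)] There is a smooth function $\rho$ with $d\rho(x_0)\ne0$ such that $U$ contains all points near $x_0$ where $\rho>\rho(x_0)$.
\item[(ii)] There is a geodesic $\gamma:[0,\ell]\to N$, with no point conjugate to $\gamma(0)=x_0$, such that $d\rho(\dot\gamma(0))=0$ and $\gamma(\ell)\in U$.
\end{enumerate}
Then $x_0\in U$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $If=0$, and extend $f$ by zero to $N$. For $x$ in the interior of $M$ put
\[
u(x,v)=\int_0^{\tau(x,v)}f(\varphi_t(x,v))\,dt,
\]
where $\tau$ is the first time at which the geodesic hits $\partial M$. Put $u=0$ elsewhere. This function is bounded, and it has parity $(-1)^{m-1}$ because $If=0$.

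The orbits that are somewhere tangent to $\partial M$ form a null set in $SN$. Along any other orbit, $u$ is locally Lipschitz with derivative $-f$; continuity at the entry points uses $If=0$. Since the flow preserves volume, $Xu=-f$ in $\mathcal D'(SN)$.

Let $U$ be as in Proposition \ref{ucp}. The set $Z=N\setminus U$ is a compact subset of $M$. Suppose that it is nonempty, and let $\rho|_Z$ attain its maximum at $x_0$. If $x_0$ is a critical point of $\rho$, then it is a strict local minimum, so it is isolated in $Z$. This contradicts Proposition \ref{ucp}, applied with any curve through $x_0$.

So $d\rho(x_0)\ne0$, and (i) holds. Let $v$ be a unit vector with $d\rho(v)=0$. Both geodesics with initial vectors $\pm v$ eventually leave $M$. By Proposition \ref{ucp}, each reaches a conjugate point, and stays in $Z$ until it does. Hence $(x_0,v)\in\Sigma$, and $\Hess\rho(v,v)>0$. But then $\rho>\rho(x_0)$ at nearby points of these geodesics, which lie in $Z$. This contradiction shows that $Z=\emptyset$.

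If $m=0$, then $u=0$ and so $f=0$. If $m\geq1$, then $u=-h$ for a bounded symmetric $(m-1)$-tensor field $h$ on $N$, supported in $M$, with $dh=f\in L^2(N)$. The symbol of $d$ is injective, so $h\in H^1(N)$ and $h|_M\in H_0^1(M)$. Thus $h$ solves the Dirichlet problem for the strongly elliptic system $d^*dh=d^*f$ in $M$. As $f$ is smooth on $M$, so is $h$ (see \cite[Section 3.3]{Sh}).
\end{proof}

Proposition \ref{ucp} reduces to a statement about first integrals, in the setting of Section \ref{sec:integrals}.

\begin{Proposition}\label{propagate}
Let $w$ be an even distribution over $D$ with $Yw=0$, holomorphic over an open set $U\subset D$. Suppose that $z_0\in\overline U$ and that every chord of $D$ through $z_0$ meets $U$. Then $w$ is holomorphic over a neighbourhood of $z_0$.
\end{Proposition}

\begin{proof}[Proof of Proposition \ref{ucp}]
Apply Section \ref{sec:integrals} to $\gamma$, with $z_0\in D\cap\R$ the point corresponding to $\gamma(0)$. Pull back $g,u,f$ and $U$ by $\Phi$. The horizontal chord through $z_0$ meets $U$ by (ii). All other chords through $z_0$ meet $U$ by (i), and $z_0\in\overline U$.

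We have two angles on the circle of directions: the Riemannian angle $\vartheta$, for a positively oriented frame, and $\theta$. The variables $e^{2i\vartheta}$ and $\mu$ differ by an automorphism of $\DD$ that depends smoothly on $z$. Hence they define the same even holomorphic distributions. Moreover,
\[
e^{i\theta}Y=\kappa\,e^{i\vartheta}X
\]
with $\kappa$ smooth, even and holomorphic. Indeed, $e^{i\theta}Y$ projects to $\bar E+\mu E$, which is a nonvanishing holomorphic section of the tautological line bundle over $\overline\DD$. The same holds for $e^{i\vartheta}X$, and $\kappa$ is the ratio of the two sections.

Take $\phi$ on $\overline\Omega$ from Proposition \ref{factor} with $k=m-1$, and put
\[
u'=e^{i(m-1)\vartheta+\phi}u .
\]
Then $u'$ is even. It is holomorphic over an open set exactly when $u$ has only modes $\ge1-m$ there. In particular it is holomorphic over $U$. Also $e^{i\vartheta}Xu'=-e^{im\vartheta+\phi}f$ is holomorphic. So $Yu'$ has only modes $\ge-1$ with respect to $\theta$.

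Lemma \ref{split} gives an even first integral $w$ with $u'-w$ holomorphic. Then $w$ is holomorphic over $U\cap D$, hence over a neighbourhood of $z_0$ by Proposition \ref{propagate}. So $u$ has only modes $\ge1-m$ near $z_0$. The same argument applied to $\bar u$ shows that it has only modes $\le m-1$ there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propagate}]
For $q\in L$, let $\Gamma_q\subset\mathcal N_q$ be the convex cone generated by the vectors $n(z,\mu)$, where $(z,\mu)$ lies on $q$ and $z\in U$. By \eqref{rotate}, the set $\Gamma=\bigcup_q\Gamma_q$ is open in $\mathcal N$, and each $\Gamma_q$ lies in an open half plane. By Lemma \ref{wedge}(b) and Proposition \ref{eow}(b), $w$ extends at every point of $\Gamma$.

Let $\mathcal W$ be the union of all wedges to which $w$ extends, and let $W$ be the resulting holomorphic function on $\mathcal W$. Compactness gives the following property.
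\begin{itemize}
\item[($*$)] Let $A_\delta$ be a smooth family of maps from a compact manifold to $\C^2$. Suppose that $A_0$ has values in $L$ and that the class of $\partial_\delta A_\delta|_{\delta=0}$ lies in $\Gamma$. Then $A_\delta$ has values in $\mathcal W$ for all small $\delta>0$.
\end{itemize}

Consider the Banach space of continuous maps $A:\overline\DD\to\C^2$ that are holomorphic in $\DD$. Let $\mathcal O$ be the open subset defined by $A(\partial\DD)\subset\mathcal W$. The moments
\[
m_k(A)=\int_{\partial\DD}W(A(\mu))\,\mu^k\,d\mu,\qquad k\ge0,
\]
are holomorphic functions on $\mathcal O$.

By hypothesis, $\Gamma_{\beta(z_0,\mu)}$ is nonempty for every $\mu\in\partial\DD$. A partition of unity gives a smooth section of $\Gamma$ along this circle. By Lemma \ref{RH}, the section is represented by the boundary values of a holomorphic map $h$. Choose a small closed disc $B$ around $z_0$ such that, for $z\in B$ and $|\mu|=1$, we have $\beta(z,\mu)\in L$ and the class of $h(\mu)$ lies in $\Gamma_{\beta(z,\mu)}$. By $(*)$, the discs
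\[
A_{z,\delta}(\mu)=\beta(z,\mu)+\delta h(\mu),\qquad z\in B,\quad 0<\delta<\delta_0,
\]
belong to $\mathcal O$. They all lie in one component $\mathcal O_0$.

Pick $z_1\in B\cap U$, and put $A^*_\delta(\mu)=\beta(z_1,(1-\delta)\mu)$. On $\partial\DD$, the derivative of $(1-\sigma)A_{z_1,\delta}+\sigma A^*_\delta$ at $\delta=0$ has class $(1-\sigma)h+\sigma n(z_1,\mu)$. For $0\le\sigma\le1$ this lies in $\Gamma$, by convexity. So $(*)$ gives $A^*_\delta\in\mathcal O_0$ for small $\delta$. Fix such a $\delta$.

By Lemma \ref{wedge}(a), each $A$ sufficiently close to $A_\delta^*$ has the form $\beta\circ\tilde A$, where $\tilde A:\overline\DD\to U\times\DD$ is close to $\mu\mapsto(z_1,(1-\delta)\mu)$. Moreover, $W_U\circ\tilde A$ is holomorphic in $\DD$. If $\delta$ was chosen small enough, Lemma \ref{wedge}(b) shows that its boundary values are $W\circ A$. By Cauchy's theorem, all $m_k$ vanish near $A_\delta^*$. They therefore vanish on all of $\mathcal O_0$.

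It follows that the functions $(z,\mu)\mapsto W(A_{z,\delta}(\mu))$ on $B\times\partial\DD$ have no negative modes. By Lemma \ref{approach}, they converge to $w$ as $\delta\to0$, as distributions over the interior of $B$. So $w$ is holomorphic there.
\end{proof}

\section{A counterexample}\label{sec:counter}

We first give a geometric condition for noninjectivity, and then verify it on a spheroid. An oriented surface with boundary has a global frame, so $\vartheta$ is globally defined. Strict concavity of $\partial M$ means that geodesics tangent to $\partial M$ enter the interior in both directions.

\begin{Proposition}\label{kernel}
Let $M$ be oriented and nontrapping, with strictly concave boundary. Suppose that the interior of every chord contains two conjugate points. Then for each $m\ge0$ there is an infinite dimensional space of $a\in C_c^\infty(M^{\rm int})$ with $I(ae^{im\vartheta})=0$. For $a\neq0$, the tensor $ae^{im\vartheta}$ is not potential.
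\end{Proposition}

\begin{proof}
The idea is that $I$ is surjective up to a finite dimensional error. The cancellation of singularities found in \cite{MSU} can then be corrected to an exact cancellation.

Let $\mathcal E$ be the space of smooth functions on $SN$ supported in $SM$. For $F\in\mathcal E$ and an oriented chord $\gamma$, with reverse $-\gamma$, put
\[
JF(\gamma)=\int_\gamma F+(-1)^m\int_{-\gamma}F .
\]
Write $F\sim F'$ if $JF=JF'$. Note that $J(ae^{im\vartheta})=2I(ae^{im\vartheta})$, and that $Xu\sim0$ for $u\in\mathcal E$.

A \emph{tube} is a flow box $\{\varphi_t\xi:\xi\in T,\ 0\le t\le\ell\}$ over $M^{\rm int}$, where $T$ is a small transversal disc. We require that the geodesic $\gamma$ from the centre $\xi_0$ of $T$ has conjugate points at two times $t_1<t_2$ in $(0,\ell)$. For $k\in C_c^\infty(T)$, let $[k]\in\mathcal E$ be the product of $k$ and a bump function of $t$ with integral one. Different bump functions give equivalent results.

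\emph{Step 1: inversion in a tube.} The space $T_{\xi_0}T$ is identified with the normal Jacobi fields along $\gamma$. A nonzero covector $\omega$ at $\xi_0$ annihilates a nonzero Jacobi field. By Sturm's theorem, this field vanishes at some $t\in[t_1,t_2]$. Let $B\subset M^{\rm int}$ be a small simple disc around $\gamma(t)$. A neighbourhood of $\xi_0$ in $T$ is identified with an open set of chords of $B$.

Consider $a\mapsto J(ae^{im\vartheta})$ on $B$. It takes values in sections of a line bundle over the manifold of unoriented chords of $B$. It is an elliptic Fourier integral operator of order $-1/2$ (see \cite[Section 2]{MSU}). Its canonical relation is the graph of an injective canonical transformation, whose image consists of the covectors that annihilate a Jacobi field with a zero in $B$. So it has a microlocal right inverse near $(\xi_0,\omega)$.

Let $A$ be a pseudodifferential operator of order zero on $T$, with kernel supported near $(\xi_0,\xi_0)$ and microsupport near $(\xi_0,\omega)$. We obtain a Fourier integral operator $Q_A$ of order $1/2$, with compactly supported kernel, such that
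\begin{equation}\label{local}
[Ak]\sim e^{im\vartheta}Q_Ak+S_Ak .
\end{equation}
Here $S_A$ has a smooth kernel and values in $\mathcal E$. To see this, note that the error is a smoothing operator whose values are supported in a fixed compact set of chords of $B$. Such data are linearly and continuously realized as $JF$, with $F$ compactly supported over $B$. Summing over a microlocal partition of unity, we get $[k]\sim e^{im\vartheta}Q_Tk+S_Tk$ for all $k$ supported near $\xi_0$.

\emph{Step 2: reduction to tubes.} Let $\xi\in SM$ be tangent to $\partial M$. By concavity, one chord ends at $\xi$ and another begins there. Choose a tube along each, and a thin flow box through $\xi$ that runs through both tubes.

Let $r$ be the signed distance to $\partial M$, positive in $M$. Since $X^2r>0$ at $\xi$, we may take $\{Xr=0\}$ as the slice $t=0$ of the box. On each orbit in the box, the set $\{r\le0\}$ is then empty or an interval containing $0$. For $F\in\mathcal E$ supported near $\xi$, put $k_\pm=\int_{\pm t>0}F\,dt$. Regard $k_+$ as a function on the transversal of the later tube, and $k_-$ on that of the earlier one. Then
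\[
u=\int_0^t\big(F-[k_+]-[k_-]\big)\,dt
\]
is compactly supported in the box and vanishes where $r\le0$. Hence $F\sim[k_+]+[k_-]$.

Any other $\xi\in SM$ lies on a single chord. In the same way, $F\sim[\int F\,dt]$ for $F\in\mathcal E$ supported near $\xi$, with one tube along that chord. A finite partition of unity and Step 1 now give continuous linear maps $Q:\mathcal E\to C_c^\infty(M^{\rm int})$ and $S:\mathcal E\to\mathcal E$ with
\[
F\sim e^{im\vartheta}QF+SF,\qquad \|SF\|_{C^j}\le C_j\|F\|_{C^0}\quad\text{for all }j.
\]

\emph{Step 3: finite codimension.} The operator $S$ is compact on the closure of $\mathcal E$ in $C^0$, and it maps this closure into $\mathcal E$. By Fredholm theory there are a finite dimensional subspace $\mathcal F\subset\mathcal E$ and bounded operators $G$ and $\Pi$ on the closure, with $\Pi$ mapping into $\mathcal F$, such that $F=(1-S)GF+\Pi F$. The identity $GF=F-\Pi F+SGF$ shows that $G$ is continuous on $\mathcal E$. Thus
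\[
F\sim e^{im\vartheta}QGF+\Pi F .
\]
Let $\mathcal F_0$ be the subspace of those $F\in\mathcal F$ that are equivalent to $ae^{im\vartheta}$ for some $a\in C_c^\infty(M^{\rm int})$. Choose such an $a=Q_0F$ depending linearly on $F\in\mathcal F_0$.

\emph{Step 4: the kernel.} In one tube, let $\omega$ annihilate the Jacobi field that vanishes at $t_1$ and $t_2$. Take $A$ elliptic at $(\xi_0,\omega)$, with small microsupport. Using $\gamma(t_1)$ and $\gamma(t_2)$ we get two versions of \eqref{local}, with operators $Q_1,S_1$ and $Q_2,S_2$. The operators $Q_1$ and $Q_2$ produce singularities in disjoint cones. This holds even if $\gamma(t_1)=\gamma(t_2)$, since a self-intersection is transversal.

Let $k_j=j^{-1/2}\chi e^{ij\sigma}$, where $d\sigma(\xi_0)=\omega$ and $\chi$ is a cutoff with small support around $\xi_0$. The functions $Q_1k_j$ and $Q_2k_j$ have $L^2$ norms bounded above and below. They are asymptotically orthogonal and tend weakly to zero. So $a_j=Q_1k_j-Q_2k_j$ tends to zero weakly in $L^2$, but not in norm. On the other hand,
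\[
a_je^{im\vartheta}\sim F_j:=(S_2-S_1)k_j,\qquad F_j\to0\text{ in }\mathcal E .
\]
By Step 3, $\Pi F_j\in\mathcal F_0$, and $a_j'=a_j-QGF_j-Q_0\Pi F_j$ satisfies $I(a_j'e^{im\vartheta})=0$. Since $a_j'-a_j\to0$ in $L^2$, the $a_j'$ also tend to zero weakly but not in norm. They cannot lie in a finite dimensional space.

Finally, suppose that $ae^{im\vartheta}=Xh$, where $h$ has degree $\le m-1$ and vanishes on the boundary. A lowest nonzero mode $h_j$ would satisfy $\eta_-h_j=0$ with zero boundary values, which is impossible. So $h=0$ and $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $N$ be the prolate spheroid
\[
x_1^2+x_2^2=r_0^2(1-x_3^2),\qquad \tfrac12<r_0<1 .
\]
Its metric is $dy^2+b(y)^2ds^2$, where $y$ is the signed distance to the equator and $b(0)=1$. The coordinate $s$ has period $\Lambda=2\pi r_0\in(\pi,2\pi)$. The curvature $K=-b''/b$ equals $1$ on the equator and increases strictly with $|y|$.

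The function $\psi_0=\int_0^yb$ is real-analytic on $N$, and $\Hess\psi_0=b'(y)g$. Hence
\begin{equation}\label{psi0}
\Hess\psi_0+K\psi_0g=k_0g,\qquad k_0(y)=\int_0^y\big(K(y)-K(t)\big)b(t)\,dt .
\end{equation}
Here $k_0>0$ for $y>0$, and $k_0=O(|y|^3)$.

Fix $\alpha>0$ with $\pi+\alpha<\Lambda<2\pi-2\alpha$. For a function $p$ on $\R$, integration by parts gives
\begin{align*}
\mathcal Tp&:=2\cos\alpha\;p(0)+p(\pi+\alpha)+p(-\pi-\alpha)\\
&\phantom{:}=\int_{-\pi-\alpha}^{\pi+\alpha}\sin(|s|-\alpha)\,(p''+p)\,ds .
\end{align*}
Take a positive $\Lambda$-periodic trigonometric polynomial that is close, as a measure, to the sum of the Dirac masses at $\Lambda\mathbb Z$. It equals $p''+p$ for a $\Lambda$-periodic trigonometric polynomial $p$, because $\Lambda\notin2\pi\mathbb Z$. Then $\mathcal Tp$ is close to $-\sin\alpha$, so
\begin{equation}\label{p}
p''+p>0,\qquad \mathcal Tp<0 .
\end{equation}

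Extend $p$ from the equator to a real-analytic function $\psi_1$ on $N$. After adding a large multiple of $x_3^2$, the form $\Hess\psi_1+K\psi_1g$ is positive definite along the equator. For small $\eps>0$ put
\[
\psi=\psi_0+\eps\psi_1,\qquad M=\{\psi\ge0\}.
\]
This is a disc on which $y\ge-C\eps$. It is close to the round hemisphere if $r_0$ is close to $1$ and $\eps$ is small.

We claim that $\Hess\psi+K\psi g>0$ on $M$. Near the equator, $\eps\psi_1$ contributes at least $c\eps g$, while $k_0\ge-C\eps^3$ on $M$. On the rest of $M$, the function $k_0$ has a positive lower bound. This proves the claim. In particular $\partial M$ is strictly concave.

Along a chord $\gamma:[0,\ell]\to M$, the function $\zeta=\psi\circ\gamma$ is nonnegative, vanishes at both ends, and satisfies $\zeta''+K\zeta>0$. Suppose that a solution $j$ of the Jacobi equation with $j(0)=0$ were positive on $(0,\ell)$. Then
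\[
0<\int_0^\ell j\,(\zeta''+K\zeta)\,dt=j(\ell)\zeta'(\ell)\le0,
\]
which is absurd. So $\gamma(0)$ has a conjugate point before $\gamma(\ell)$. By continuity, the interior of the chord contains two conjugate points.

It remains to show that, for small $\eps$, no geodesic segment in $M$ has five mutually conjugate points. Since $K\ge1$, this also gives nontrapping. Suppose that there are $\eps_i\to0$ and segments $\gamma_i$ in the corresponding discs, each running from the first to the last of five consecutive conjugate points. Their lengths are at most $4\pi$. A subsequence converges to a segment $\gamma$ in $\{y\ge0\}$ with five mutually conjugate points.

Suppose first that $\gamma$ does not lie in the equator. Then $y>0$ in its interior, so $(\psi_0\circ\gamma)''=b'(y)<0$ there. The function $(\psi_0\circ\gamma)'$ solves the Jacobi equation and has at most one zero. By Sturm's theorem no nonzero solution has more than two zeros, a contradiction.

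Thus $\gamma$ lies in the equator and has length $4\pi$. Put $\delta_i=\eps_i+\max|\psi_0\circ\gamma_i|$, and pass to a subsequence with $\eps_i/\delta_i\to c\in[0,1]$. By \eqref{psi0}, we may also suppose that $\psi_0\circ\gamma_i/\delta_i$ converges to a solution $\zeta_0$ of $\zeta_0''+\zeta_0=0$, with $\max|\zeta_0|=1-c$. Parametrize $\gamma$ by $s$. Since $\psi\ge0$ on $\gamma_i$, we get
\[
\zeta_0+cp\ge0\quad\text{on an interval of length }4\pi .
\]
If $c=0$, this is impossible because $\zeta_0\neq0$. If $c>0$, recall that $\Lambda<2\pi-2\alpha$. After a translation by a multiple of $\Lambda$, the interval therefore contains $[-\pi-\alpha,\pi+\alpha]$. Then $0\le\mathcal T(\zeta_0+cp)=c\,\mathcal Tp$, contradicting \eqref{p}.

So Proposition \ref{kernel} applies to $M$. Taking real and imaginary parts gives the assertion for real tensor fields as well.
\end{proof}

\end{document}
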